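\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[margin=1in]{geometry}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\def\E{\mathbf{E}}
\def\Pr{\mathbf{Pr}}
\def\whp{\textbf{whp}}
\def\G{\Gamma}\def\La{\Lambda}\def\a{\alpha}\def\e{\epsilon}\def\k{\kappa}
\def\cA{\mathcal{A}}\def\cE{\mathcal{E}}\def\cT{\mathcal{T}}\def\cW{\mathcal{W}}

\title{Triangular Embeddings of Complete Graphs\\ in Random Uniform Hypergraphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A complete surface on $n$ vertices is a set of triples in which the link of every vertex is a Hamilton cycle on the other $n-1$ vertices. Equivalently, it is a triangular embedding of $K_n$. We prove that for $n\equiv0,1\pmod 3$, with high probability, the random $3$-uniform hypergraph process contains a complete surface as soon as every pair lies in two triples. The surface can be taken non-orientable, and also orientable if $n\equiv0,3,4,7\pmod{12}$. This is best possible. It follows that $K_n$ has $n^{n^2/3-o(n^2)}$ triangular embeddings. The proof also gives the exact genus of every large graph of sufficiently high minimum degree, and of $G_{n,p}$ for constant $p$.
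\end{abstract}

\section{Introduction}
Perfect matchings and loose Hamilton cycles in random hypergraphs are now well understood. Their thresholds were found in \cite{JKV} and \cite{DF}, and their hitting times in \cite{Kahn} and \cite{LL}. One dimension higher, the role of a perfect matching is played by a Steiner triple system, whose links are all perfect matchings. After work in \cite{SSS,KKKMO}, its threshold was shown to have order $(\log n)/n$ in \cite{JP,Kee}. In this paper we treat the corresponding analogue of a Hamilton cycle.

A \emph{complete surface} on $[n]$ is a set $S$ of triples such that, for every $v$, the graph $\{xy: vxy\in S\}$ is a Hamilton cycle on $[n]\setminus\{v\}$. The triples are then the faces of an embedding of $K_n$ in a closed surface. The existence of such embeddings is a central case of the Map Colour Theorem.

\begin{theorem}[Ringel, Youngs and others, see \cite{Rin}]\label{thRY}
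Let $n\ge8$. A non-orientable complete surface on $[n]$ exists if and only if $n\equiv0,1\pmod 3$. An orientable one exists if and only if $n\equiv0,3,4,7\pmod{12}$.
\end{theorem}

Give the triples of $[n]$ independent uniform arrival times in $[0,1]$, and let $H_p$ consist of those that arrive by time $p$. Thus $H_p$ is the binomial hypergraph $H_{n,p;3}$. Let $\tau$ be the first time at which every pair lies in at least two triples. Our main result is the following.

\begin{theorem}\label{thmain}
If $n\equiv0,1\pmod3$ then \whp\footnote{That is, with probability tending to $1$ as $n\to\infty$ through the stated values.} $H_\tau$ contains a non-orientable complete surface. If $n\equiv0,3,4,7\pmod{12}$ then \whp\ $H_\tau$ contains an orientable complete surface.
\end{theorem}

No complete surface can appear before time $\tau$, and \whp\ $\tau=(2+o(1))(\log n)/n$. So $2(\log n)/n$ is the sharp threshold. We know of no earlier upper bound for this threshold. The closest result on surfaces is that of Luria and Tessler \cite{LT} on $2$-spheres that contain every vertex. Those have only $2n-4$ faces.

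The number of triangular embeddings of $K_n$ has also been studied. Bounds of the form $2^{an^2}$ \cite{BGGS}, and later $n^{an^2}$ with a small constant $a$ \cite{GG,GK}, were obtained for special families of $n$. Theorem~\ref{thmain} gives the correct constant for all admissible $n$.

\begin{corollary}
In each of the two cases of Theorem~\ref{thmain}, the number of non-isomorphic complete surfaces of that kind is $n^{n^2/3-o(n^2)}$.
\end{corollary}

Indeed, a complete surface has $f=n(n-1)/3$ faces, so there are at most $\binom{\binom n3}{f}\le(en/2)^f$ of them. A first moment bound at $p=3(\log n)/n$ shows that there are at least $p^{-f}/2$. Division by $n!$ affects neither estimate.

The proof does not use Theorem~\ref{thRY}, and it applies to other graphs.

\begin{theorem}\label{thgenus}
There is $\xi>0$ such that the following holds for every fixed $\a\in(0,1]$ and all large $n$. Let $\G$ be a graph on $n$ vertices in which every set of $s\le8$ vertices has $(1\pm\xi)\a^sn$ common neighbours. Then the orientable and non-orientable genus of $\G$ are
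$$\left\lceil\frac{e(\G)-3n+6}{6}\right\rceil\qquad\text{and}\qquad\left\lceil\frac{e(\G)-3n+6}{3}\right\rceil .$$
\end{theorem}

In particular, a large graph of minimum degree at least $(1-\xi/8)n$ triangulates a surface whenever Euler's formula allows it. This answers a question of Mohar and Thomassen \cite[Section 4.4]{MT}. The theorem also gives the exact genus of $G_{n,p}$ for constant $p$, \whp. Its asymptotic value was found in \cite{AG,RT}.

Our plan loosely resembles that of Dudek and Frieze \cite{DF}. The second moment method fails for loose Hamilton cycles in $H_{n,p;k}$. They therefore extract a sparse regular hypergraph, built from matchings, and compute the second moment for a related problem in which the degrees no longer fluctuate. We too begin by extracting a sparse, nearly regular hypergraph. A matching in it supplies all but $o(n^2)$ faces of a random complete surface. Our related problem is to find the missing faces, and its second moment is small enough to be iterated as in \cite{FKNP,KNP,PP}.

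The random surface is built with tools from design theory. These are nested random reserves \cite{KKKMO,JP,Kee}, regularity boosting \cite{GKLO}, refined absorbers \cite{DP2} and spread boosters \cite{SSS,DKP}. The new difficulty is that all $n$ links must be connected. We deal with it by never closing a link cycle during the approximate covering, and by building the absorber from long thin tori whose effect on each link can be prescribed.

\section{Proof of Theorems \ref{thmain} and \ref{thgenus}}

Throughout, $n$ is large and logarithms are natural. Let $\G$ be a graph on $[n]$, and regard each edge as two opposite \emph{arcs}. A \emph{patch} is a set of arc-disjoint directed cycles of length at least three, called \emph{faces}. A face containing $x\to v\to y$ has a \emph{corner} $x\mapsto y$ at $v$, which \emph{leaves along} the arc $v\to y$. The corners at $v$ form the \emph{link} at $v$. This is a digraph on the neighbours of $v$, whose components are directed cycles and directed paths, possibly single vertices.

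A patch is \emph{open} if no link contains a cycle. An edge is \emph{touched} if the patch uses at least one of its arcs. A triangle with two untouched edges can be added to an open patch without closing a link cycle.

A \emph{completion} of a patch $P$ is obtained by adding directed triangles to $P$ so that all arcs are used and every link is a single cycle. It describes an embedding of $\G$ in an orientable surface.

Suppose that a patch uses all arcs, has $f$ faces, and has $c$ link cycles in total. The permutation of the arcs that follows the faces has $f$ cycles, arc reversal has $e(\G)$ cycles, and their product has $c$ cycles. Comparing signs gives
\begin{equation}\label{parity}
c-e(\G)+f\equiv0\pmod 2.
\end{equation}

Here is our main auxiliary result.

\begin{theorem}\label{thaux}
There are constants $\xi_1,c_1>0$ and $t\ge1$ such that the following holds for fixed $\a\in(0,1]$ and large $n$. Let $P$ be an open patch in $\G$ that has $f$ faces and leaves $r$ arcs unused. Let $\G_0$ be the graph of untouched edges. Suppose that
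\begin{enumerate}[\rm({A}1)]
\item every set of $s\le8$ vertices has at least $(1-\xi_1)\a^sn$ common neighbours in $\G_0$, and at most $(1+\xi_1)\a^sn$ in $\G$;
\item $3\mid r$, and $n-e(\G)+f+r/3$ is even.
\end{enumerate}
Then $P$ has a completion. Suppose also that $\a=1$, that $\log n\le\La\le2\log n$, and that $\cW$ is a set of triples for which
\begin{enumerate}[\rm({A}1)]\setcounter{enumi}{2}
\item every edge of $\G$ with an unused arc lies in at most $\La+\La^{0.9}$ triples of $\cW$, and in at least $\La-2\La^{0.9}$ triples of $\cW$ whose other two pairs are in $\G_0$.
\end{enumerate}
Then there is a random completion such that the set $F$ of added triples outside $\cW$ satisfies
\begin{equation}\label{overlap}
\E\,(1+n/t)^{|Q\cap F|}\le\exp\{|Q|(\log n)^{-c_1}\}
\end{equation}
for every set $Q$ of triples that covers no pair more than twice.
\end{theorem}

Non-orientable surfaces are handled as follows. A \emph{band} on five vertices labelled by $\mathbb Z_5$ consists of the five triples $\{i,i+1,i+2\}$. It is a M\"obius strip, with inner edges $\{i,i+1\}$ and a boundary pentagon formed by the edges $\{i,i+2\}$. To \emph{reserve} a band, we delete its inner edges from the graph and put the pentagon, directed cyclically, into the patch. In a completion we replace the pentagon by the band. This lengthens five links, keeps them cycles, and adds a crosscap.

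\begin{proof}[Proof of Theorem \ref{thgenus}]
Euler's formula gives the lower bounds. Put $\xi=\xi_1/2$. Let $k$ be twice the claimed orientable genus, or the claimed non-orientable genus, and put $j=3k-(e(\G)-3n+6)$. Then $0\le j\le5$. In the orientable case let $b=0$. Otherwise choose $b\in\{1,2\}$ with $b\equiv k\pmod 2$.

Reserve $b$ vertex-disjoint bands, and add one face of length $3+j$ on other vertices. This patch is open and satisfies (A1). We have $r/3=e(\G)-k-n+1-5b$, and the quantity in (A2) equals $2-k+b$, which is even. Complete the patch and restore the bands. The resulting surface has Euler characteristic $2-k$, and is orientable exactly when $b=0$.
\end{proof}

For Theorem~\ref{thmain} we need two more lemmas. The first turns \eqref{overlap} into a statement about random sets.

\begin{lemma}\label{lemmoment}
Let $F$ be a random subset of a finite set $V$, of size at most $\ell$. Let $0<\eta\le1/4$ and $0<p<1$. Suppose that $\E(1+e/p)^{|Q\cap F|}\le e^{\eta|Q|}$ whenever $Q$ is contained in a possible value of $F$. Then the union of $\lfloor2\log\ell/\log(1/\eta)\rfloor+1$ independent $p$-random subsets of $V$ contains a possible value of $F$ with probability $1-O(\sqrt\eta)$.
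\end{lemma}

Put $\La=\frac74\log n$ and $p_1=\La/n$, and let $p_2=\frac{15}8(\log n)/n$ and $p_3=3(\log n)/n$. It is standard that $p_2<\tau<p_3$ \whp. Call a pair \emph{atypical} if its degree in $H_{p_1}$ differs from $\La$ by more than $\La^{0.9}$.

\begin{lemma}\label{lemstart}
Fix $b\in\{0,1,2\}$. Then \whp\ we can reserve $b$ vertex-disjoint bands of $H_{p_1}$ in $K_n$, and add directed triangles from $H_\tau$, so that the following hold. The resulting patch $P$ is open. Each added triangle contains an atypical pair. Each atypical pair is deleted or has both arcs used. Conditions {\rm(A1)} and {\rm(A3)} hold with $\a=1$ and $\cW=H_{p_1}$.
\end{lemma}

\begin{proof}[Proof of Theorem \ref{thmain}]
Let $\chi=n-n(n-1)/6$. In the orientable case $\chi$ is even, and we take $b=0$. In the non-orientable case take $b\in\{1,2\}$ with $b\equiv\chi\pmod2$.

Reveal $H_{p_1}$ and the arrival times of all triples that contain an atypical pair. On the event $\tau>p_2$ this determines $\tau$, and it determines whether a patch $P$ as in Lemma~\ref{lemstart} exists. Assume that $\tau>p_2$ and fix such a patch. Here $r\equiv n(n-1)\equiv0\pmod3$, and the quantity in (A2) is $\chi+b$. So Theorem~\ref{thaux} applies with $\cW=H_{p_1}$.

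The set $F$ that it provides contains only unrevealed triples. These lie in $H_{p_2}\subseteq H_\tau$ independently, each with probability at least $(\log n)/(8n)$. Apply Lemma~\ref{lemmoment} with $p=et/n$, $\ell=n^2$ and $\eta=(\log n)^{-c_1}$. It needs total density
$$O\left(\frac{\log n}{n\log\log n}\right).$$
Hence \whp\ $H_\tau$ contains a possible value of $F$, and so contains every triangle of the corresponding completion. Restoring the bands gives the required surface.
\end{proof}

\section{Auxiliary results}

Besides the Chernoff bounds we use three known results. The first is the case of uniformity $3$ and $\beta=1/25$ of the ``nibble with reserves'' theorem, in the form stated in \cite[Section 2]{DP2}.

\begin{theorem}[Delcourt and Postle \cite{DP1}]\label{thnibble}
There is $\sigma_0>0$ such that the following holds for large $D$. Let $U$ and $Y$ be disjoint sets. Let $\mathcal H_1$ be a $3$-graph on $U$ with all degrees in $[(1-D^{-1/25})D,D]$. Let $\mathcal H_2$ be a $3$-graph whose edges have one vertex in $U$ and two in $Y$, with degrees at least $D^{1-\sigma_0}$ on $U$ and at most $D$ on $Y$. If $\mathcal H_1\cup\mathcal H_2$ has codegrees at most $1$, then it has a matching that covers $U$.
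\end{theorem}

\begin{theorem}[Local lemma distribution \cite{HSS}; see also \cite{DKP}]\label{thLLL}
Consider bad events determined by independent random variables. Suppose that each has probability at most $q$ and shares variables with at most $d\ge1$ others, where $4qd\le1$. Then with positive probability no bad event occurs. Conditioning on this multiplies the probability of any event by at most $e^{6qN}$, where $N$ is the number of bad events that share a variable with it.
\end{theorem}

\begin{theorem}[Montgomery \cite{Mon}]\label{thtemplate}
For every $h\ge1$ there is a bipartite graph with parts $I$ and $Y\sqcup Z$, where $|Z|=2h$ and $|I|=|Y|+h\le3h$, with the following properties. Its maximum degree is at most an absolute constant. For every $h$-set $Z'\subseteq Z$ it has a perfect matching between $I$ and $Y\cup Z'$.
\end{theorem}

(For bounded $h$, take $Y=\emptyset$ and a complete bipartite graph.) We fix $\sigma=\min\{\sigma_0/5,1/2000\}$.

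\subsection{Iterating the second moment (the proof of Lemma \ref{lemmoment})}

We use the minimal fragments of Park and Pham \cite{PP}. Put $\rho=\sqrt\eta$ and $m_i=\rho^i\ell$. After round $i$, some possible values $F$ \emph{survive}. Each survivor has a fragment $A(F)\subseteq F$ of size at most $m_i$, whose union with the random sets chosen so far contains a possible value. Initially all values survive and $A(F)=F$.

Let $W$ be the next random set. For a survivor $F$, let $T(F,W)$ be a smallest set of the form $A(F')\setminus W$, where $F'$ is a survivor with $A(F')\subseteq A(F)\cup W$. Then $T(F,W)\subseteq A(F)$. This is the new fragment, and $F$ is discarded if its size exceeds $m_{i+1}$.

For each set $Z$ that contains an old fragment, fix one such fragment $Q(Z)$. If $T=T(F,W)$ and $Z=W\cup T$, then $Q(Z)\setminus W$ is a candidate for $T(F,W)$ and is contained in $T$. So $T\subseteq Q(Z)$ by minimality. The probability of the outcome $W$ is at most $p^{-|T|}$ times that of the outcome $Z$. Therefore the expected measure of the discarded values is at most
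$$\max_Z\sum_{T\subseteq Q(Z),\ |T|>m_{i+1}}p^{-|T|}\,\Pr(T\subseteq F)\le e^{-m_{i+1}}\left(e^{\eta m_i}-1\right)\le\rho\,m_{i+1}e^{-m_{i+1}/2}.$$
The $m_i$ form a geometric sequence of ratio at most $1/2$, so these bounds sum to $O(\rho)$. After the stated number of rounds $m_i<1$. With probability $1-O(\rho)$ some value has survived, and its fragment is empty. \qed

\subsection{Atypical pairs (the proof of Lemma \ref{lemstart})}

Call a pair \emph{low} if its degree in $H_{p_1}$ is less than $\sqrt\La$. Two pairs are adjacent if they lie in a common triple of $H_{p_3}$. Put $s=\lceil\La^{0.3}\rceil$. We claim that \whp
\begin{enumerate}[(a)]
\item every pair has fewer than $s$ atypical pairs within distance $2$;
\item there are at most $\sqrt n$ low pairs, and none is within distance $2$ of another low pair or of a pair in a band of $H_{p_1}$;
\item $H_{p_1}$ contains two vertex-disjoint bands.
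\end{enumerate}

If (a) fails at a pair $g$, then there is a sequence of at most $2s$ triples of $H_{p_3}$ that covers $s$ atypical pairs, in which each triple contains $g$ or a pair of an earlier triple. The expected number of choices of $g$, such a sequence, and $s$ pairs covered by it is at most $n^2\La^{O(s)}$. Given these choices, ignore the triples of the sequence and all triples containing two of the $s$ pairs. This changes each of the $s$ degrees by at most $3s$ and makes them independent. So all $s$ pairs are atypical with probability $\exp\{-\Omega(s\La^{0.8})\}$, which proves (a).

A pair is low with probability $n^{-7/4+o(1)}$. The expected number of bands is $n^{o(1)}$, and the expected number of pairs of pairs within distance $2$ is $n^{2+o(1)}$. Ignoring the boundedly many shared triples as before, we get (b) from the first moment. Any $j$ triples of a band span at least $j$ vertices, and $np_1\to\infty$. So (c) follows from the second moment, applied in each half of $[n]$.

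Reserve the bands. For each low pair take two triples of $H_\tau$ containing it, and direct them so that they use its two arcs. By (b), each of these triangles has two untouched edges when it is added. Next go through the unused arcs of the remaining undeleted atypical pairs. Cover each by a triple of $H_{p_1}$ whose other two pairs are untouched, undeleted and not atypical.

Each atypical pair accounts for at most five touched edges, and the bands for at most twenty touched or deleted ones. By (a), at all times,
\begin{equation}\label{blocked}
\begin{array}{c}
\text{at most $5s+20$ triples of $H_{p_1}$ through a given pair}\\
\text{contain another pair that is touched, deleted or atypical.}
\end{array}
\end{equation}
Since $5s+20<\sqrt\La$, the covering succeeds. The patch is open, and \eqref{blocked} gives (A3).

Finally, fix $v$ and count the triples $vxy$ of $H_{p_1}$ with $vx$ touched or deleted. Summing \eqref{blocked} over $y$ gives at most $(5s+20)n$. Each such pair $vx$ that is not low contributes at least $\sqrt\La$. So there are $o(n)$ such pairs at $v$, and (A1) holds. \qed

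\subsection{Covering arcs without closing link cycles}

In this subsection $P$ is an open patch and $G$ is a set of arcs not used by $P$. A directed triangle of $G$ is \emph{safe} if adding it to $P$ closes no link cycle. A digraph is \emph{balanced} if every in-degree equals the corresponding out-degree.

For vertex sets $S,S'$, let $N(S,S')$ be the set of $z$ such that $G$ contains all arcs from $S$ to $z$ and all arcs from $z$ to $S'$. Such a $z$ is \emph{good} if no path in the link at $z$ runs from a vertex of $S'$ to a different vertex of $S$. We call $(P,G)$ \emph{$(\xi,\a)$-typical} if $G$ is balanced and, whenever $s=|S|+|S'|\le6$,
\begin{enumerate}[(i)]
\item $N(S,S')$ contains at least $(1-\xi)\a^sn$ good vertices;
\item $|N(S,S')|\le(1+\xi)\a^sn$ if $S\cap S'=\emptyset$.
\end{enumerate}
If $x\to y$ is in $G$, $y\in S$ and $x\in S'$, then all but at most two good vertices $z$ give a safe triangle $x\to y\to z\to x$. The exceptions come from the corners at $x$ and $y$.

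In the next two lemmas we assume that
$$\a\ge n^{-1/20},\qquad(\log n)^{\sigma/2}\le D\le n^{1/40}.$$
A family of safe triangles is \emph{$D$-regular} if every arc of $G$ lies in $D\pm D^{0.95}$ of them.

\begin{lemma}\label{lemregular}
There is an absolute constant $\xi_0>0$ such that, if $(P,G)$ is $(\xi_0,\a)$-typical, then there is a random $D$-regular family $\cT$ with
$$\Pr(T\subseteq\cT)\le\left(8D/(\a^2n)\right)^{|T|}\quad\text{for every set $T$ of directed triangles.}$$
\end{lemma}

\begin{proof}
We first find weights $(1\pm O(\xi_0))/(\a^2n)$ on the safe triangles that sum to exactly $1$ at every arc. Every arc is in $(1\pm2\xi_0)\a^2n$ safe triangles. Start with equal weights of total $|G|/3$. Let $r(v)$ be the out-degree of $v$ minus the total weight at $v$. Then $r(v)=O(\xi_0\a n)$ and $\sum_vr(v)=0$.

For each ordered pair $u\ne v$ there are at least $\a^5n^2/2$ arcs $a\to b$ that form safe triangles with both $u$ and $v$. Transfer total weight $r(u)/n$ from the triangles $vab$ to the triangles $uab$, evenly over these arcs. Together these transfers add exactly $r(v)$ to the weight at each $v$. A given triangle takes part in $O(\a^2n)$ of them, so its weight changes by $O(\xi_0/(\a^2n))$.

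Let $f(x,y)=O(\xi_0)$ be $1$ minus the weight now at the arc $x\to y$. Since $G$ is balanced, $f$ sums to zero over the arcs leaving any vertex, and over the arcs entering any vertex. Given $x\to y$, choose uniformly and in turn: a vertex $o$; a common out-neighbour $x'$ of $o$ and $x$; an in-neighbour $y''$ of $y$; and a common out-neighbour $y'$ of $o$ and $y''$. Consider the signed sum of arcs
\begin{equation}\label{wheel}
(x,y)+\big[(o,x')-(x,x')\big]+\big[(y'',y')-(o,y')-(y'',y)\big].
\end{equation}
Choose $w$ uniformly from the vertices that form safe triangles with all six arcs. There are at least $\a^6n/2$ of these. The corresponding signed sum of six triangles has arc sums given by \eqref{wheel}, because the arcs at $w$ cancel. Add $f(x,y)$ times its expectation to the weights, for every arc $x\to y$.

The expectation of the first bracket depends only on $x$, and that of the second only on $y$. So the brackets cancel in total, and every arc now has weight $1$. Each choice of $(o,x',y'',y',w)$ has probability $O(\a^{-11}n^{-5})$. By (ii), a given triangle occurs in $O(\a^9n^4)+O(n^3)=O(\a^9n^4)$ configurations, where the second term counts those with a repeated vertex. So its weight again changes by $O(\xi_0/(\a^2n))$. For small $\xi_0$ all weights lie in $[0,2/(\a^2n)]$.

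Keep each triangle independently with probability $D\log^2n$ times its weight. Condition on the event, which holds \whp, that all arc degrees are $(D\pm D^{0.95}/2)\log^2n$. Now keep each remaining triangle with probability $1/\log^2n$. An arc has degree outside $D\pm D^{0.95}$ with probability at most $e^{-\sqrt D}$, and this event shares variables with $O(D\log^2n)$ others. Condition on none of them occurring, using Theorem~\ref{thLLL}. Each of the two conditionings costs a factor of at most $2^{|T|}$.
\end{proof}

\begin{lemma}\label{lemstep}
Let $(P,G)$ be $(\xi,\a)$-typical with $\xi\le\xi_0$, let $\cT$ be $D$-regular, and put $\rho=D^{-\sigma}$. There is a random open patch $P'$, obtained by adding members of $\cT$ to $P$, such that the set $G'$ of arcs of $G$ left unused has the following properties. The pair $(P',G')$ is $(\xi+20\rho,\rho\a)$-typical, and $\Pr(Z\subseteq G')\le(2\rho)^{|Z|}$ for every $Z\subseteq G$.
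\end{lemma}

\begin{proof}
Put $K=\lceil D^{1/100}\rceil$, so that $1/K\le\rho^{20}$. Give every path in every link of $P$ an independent uniform \emph{height} and \emph{colour} in $[K]$. Independently label every arc of $G$ by $R$ with probability $\rho$, by $Y$ with probability $\rho^2$, and by $O$ otherwise.

An arc $x\to y$ of $G$ has two associated paths: the one ending at $x$ in the link at $y$, and the one starting at $y$ in the link at $x$. The arc is \emph{blocked} if the first has height $K$ or the second has height $1$. A triangle of $\cT$ is \emph{permitted} if each of its corners leads from a path of some height $h$ to a path of height $h+1$ and the same colour. Its arcs are then unblocked. Any set of arc-disjoint permitted triangles can be added to $P$ without closing a link cycle.

Fix an arc, and condition on its two paths so that it is unblocked. As the triangles of $\cT$ through it are safe, they involve disjoint sets of further variables. Each is permitted with probability $q=(K-1)/K^7$. Put $D'=(1-\rho-\rho^2)^2qD$, which is at least $D^{0.93}$. The bad event for this arc is that it is unblocked and that, among the permitted triangles through it, one of the following fails:
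\begin{itemize}
\item $(1\pm2D^{-1/20})D'$ have both other arcs labelled $O$;
\item at least $\rho^4D'/2$ have both other arcs labelled $Y$;
\item at most $D'$ have another arc labelled $Y$.
\end{itemize}
This event has probability at most $e^{-\sqrt D}$. It involves $O(D)$ variables, and each variable is involved in $O(D)$ bad events. Condition on no bad event occurring. By Theorem~\ref{thLLL}, this multiplies the probability of an event involving $N$ variables by at most $\exp\{O(NDe^{-\sqrt D})\}$.

Apply Theorem~\ref{thnibble} with degree parameter $(1+2D^{-1/20})D'$. Here $U$ is the set of unblocked arcs labelled $O$, and $Y$ is the set of arcs labelled $Y$. The edges of $\mathcal H_1$ and $\mathcal H_2$ are the permitted triangles with labels $OOO$ and $OYY$. The degree conditions hold by the choice of $\sigma$. Add the resulting matching to $P$ to obtain $P'$. Then $G'$ is balanced, contains every arc labelled $R$, and is contained in the set $G^+$ of arcs that are blocked or labelled $R$ or $Y$.

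An arc can lie in $G^+$ because of its label or because of one of its two paths. A path cannot have both height $1$ and height $K$, so it blocks at most one arc. Summing over the possible reasons, we have before conditioning
\begin{equation}\label{survive}
\Pr(Z\subseteq G^+)\le(\rho+\rho^2+2/K)^{|Z|}.
\end{equation}

It remains to check typicality. Fix $S,S'$ with $s=|S|+|S'|\le6$. A good vertex $z$ certainly remains good if its $s$ arcs are labelled $R$ and, for all distinct $x\in S$ and $y\in S'$, the paths at $z$ containing $x$ and $y$ have different colours. These events are independent for different $z$ and have probability at least $\rho^s(1-9/K)$. If $S\cap S'=\emptyset$, then the events that all $s$ arcs of $z\in N(S,S')$ lie in $G^+$ are also independent, and \eqref{survive} bounds their probabilities.

In either case there are $N\ge\a^6n/2$ trials, involving $O(N)$ variables. The relevant bound fails by a factor $1\pm\rho$ with probability $\exp\{-\Omega(\rho^8N)\}$. This remains true after the conditioning, since $De^{-\sqrt D}=o(\rho^8)$. As $\rho^8N\ge\sqrt n$, a union bound shows that $(P',G')$ is \whp\ $(\xi+20\rho,\rho\a)$-typical. Condition on this event as well. The two conditionings turn \eqref{survive} into a bound of at most $(2\rho)^{|Z|}$.
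\end{proof}

\subsection{An absorber that connects the links}

We begin with a directed version of the refined absorbers of \cite{DP2}. For the moment we allow loops and parallel arcs.

\begin{lemma}\label{lemvirtual}
Let $X$ be an oriented graph on $[n]$ of maximum degree at most $\Delta_0$, where $1\le\Delta_0\le n/4$. There are a directed multigraph $A^*$ on $[n]$, of maximum degree $O(\sqrt{n\Delta_0}\log^2n)$, and a family $\cA^*$ of closed directed trails of length three in $X\cup A^*$, with the following properties. Every arc lies in $O(1)$ members of $\cA^*$. For every balanced $L\subseteq X$ with $3\mid|L|$, some members of $\cA^*$ partition $L\cup A^*$.
\end{lemma}

\begin{proof}
Write $[x,y,z]$ for the formal sum $(x,y)+(y,z)+(z,x)$, where the vertices may coincide. If $f$ is a circulation and $\phi$ is any map of the vertices, then the image circulation $\phi f$ satisfies
\begin{equation}\label{move}
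f-\phi f=\sum_{x,y}f(x,y)\big([x,y,\phi y]-[x,\phi x,\phi y]\big).
\end{equation}
Indeed, the bracket equals $(x,y)-(\phi x,\phi y)+(y,\phi y)-(x,\phi x)$, and the last two terms cancel in the sum. We call an application of \eqref{move} a \emph{move}.

We first find a list of triangles $T$ and positive integers $M_T$, independent of $L$, such that
\begin{equation}\label{integral}
L=\sum_Tc_TT\ \text{ for some integers }|c_T|\le M_T,\qquad\max_v\sum_{T\ni v}M_T=O(\sqrt{n\Delta_0}\log^2n).
\end{equation}
Choose $N=2^k$ with $n\Delta_0\le N^2\le4n\Delta_0$, and put $N_j=N/2^j$. We work with auxiliary vertices, to be identified with vertices of $[n]$ later.

At level $j$ there will be $4^j$ non-negative integer circulations, each on its own copy of $\mathbb Z_{N_j}$. Level $0$ is obtained by moving $L$ along reduction modulo $N$. Given a circulation at level $j<k$, move it along reduction modulo $N_{j+1}$ to a fresh copy of $\mathbb Z_{N_{j+1}}$, and call the result $f$. By the integrality of circulations, applied twice, $f$ is a sum of four non-negative integer circulations, each at most $\lceil f/4\rceil$. Move each of these to its own copy.

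Let $X_j(a,b)$ count the arcs of $X$ from residue class $a$ to residue class $b$ modulo $N_j$. By induction, every circulation at level $j$ is bounded by $4^{-j}X_j(a,b)+j$. This bound sums to $O(2^{-j}kN)$ over the arcs at any vertex. At level $k$ each circulation consists of $O(k)$ loops at a single vertex. Go through these vertices in order. At each vertex $z$ subtract a multiple of $[z,z,z]$ and move the remaining zero, one or two loops to the next vertex. Nothing is left at the end, because $3\mid|L|$.

Take the bounds just found as the $M_T$. Level $j$ uses $O(2^jN)$ auxiliary vertices, each with load $O(2^{-j}kN)$. Distribute them evenly over $[n]$. As $N\le n$, each vertex receives load $O(kN)$ per level. This proves \eqref{integral}.

Now put into $\cA^*$ a total of $2M_T$ copies of each $T$, each copy having three private arcs in $A^*$. For an ordered pair $(x,y)$, let $2h$ be the number of private arcs from $x$ to $y$, and let $Z$ be the set of these arcs. Given $L$, use $M_T+c_T$ copies of $T$. By \eqref{integral} this leaves $h-L(x,y)$ members of $Z$ uncovered. If $x\to y$ is in $X$, add it to $Z$ along with one more new arc of $A^*$. In all cases, exactly half of the members of $Z$ are uncovered arcs of $L\cup A^*$.

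Apply Theorem~\ref{thtemplate} to $Z$. Represent each vertex of $Y$ by a new arc $x\to y$, and each vertex of $I$ by a new loop at $y$ together with a new arc $y\to x$. Every edge of the bipartite graph gives a closed trail of length three, which we add to $\cA^*$. The perfect matchings cover exactly what remains.
\end{proof}

Now let $\G,P,\G_0$ be as in Theorem~\ref{thaux}, with $\xi_1=\xi_0/3$; we may assume $\xi_0\le1/10$. Put
$$\e=1/200,\qquad\k=n^{-\e},\qquad\Delta=n^{1-\e/3},\qquad m=\lceil12\log n\rceil.$$
Form an oriented graph $X_1$ by giving each edge of $\G_0$, independently, each of its two directions with probability $\k$, and omitting it otherwise. Then \whp\ $X_1$ has maximum degree at most $3\k n$, and every ordered pair of vertices is joined by at least $\a^2\k^2n/2$ directed paths of length two in $X_1$. If this fails, we stop.

\subsubsection{Placing gadgets}
We will place six batches of \emph{gadgets} in $\G_0$. A gadget has at least one \emph{root}, which is already placed, and $O(\log n)$ \emph{new} vertices. These are ordered so that each has at most eight earlier neighbours. Its \emph{new edges} are those with a new end.

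Suppose that in the current batch no vertex is a root of more than $\Delta_1$ gadgets. We place the new vertices one at a time. Each is chosen uniformly from the vertices that
\begin{itemize}
\item are joined to its earlier neighbours by edges of $\G_0$ not yet used by $X_1$ or by any gadget;
\item do not yet occur in this gadget;
\item have been chosen fewer than $\Delta_1\log^2n$ times in this batch.
\end{itemize}
The last rule excludes $O(n/\log n)$ vertices, and the batch adds $O(\Delta_1\log^3n)$ to each degree. In every batch, $\Delta_1$ will be at most a constant times the maximum degree of what has been built so far, including $A^*$. So all degrees stay below $n^{1-\e/2}(\log n)^{O(1)}\le\Delta$. By (A1) there are always at least $\a^8n/2$ choices. We write $B$ for the graph formed by the edges of $X_1$ and all new edges.

\smallskip\noindent\emph{Batch 1.} For each arc $u\to v$ of $X_1$, add a path $v\to w\to u$ with $w$ new. Together with $X_1$ this gives a balanced oriented graph $X$.

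\smallskip\noindent\emph{Batch 2.} Apply Lemma~\ref{lemvirtual} to $X$. Replace each arc of $A^*$ by a directed path of length four with new inner vertices. Every member of $\cA^*$ becomes a closed directed trail whose length is divisible by $3$ and at most $12$.

\smallskip\noindent\emph{Batch 3.} For each such trail $v_1\dots v_\ell$ we add a directed form of the transformer of \cite{BKLO}. Take $\ell/3$ directed triangles on new vertices, sharing one vertex, and let $u_1\dots u_\ell$ be a closed trail that traverses them. Add new vertices $z_i$, $i\in\mathbb Z_\ell$, and the arcs
$$z_{i-1}\to z_i,\qquad v_{i+1}\to z_i\to v_i,\qquad u_{i+1}\to z_i\to u_i.$$
The gadget alone is partitioned by the triangles $u_iu_{i+1}z_i$ and $z_{i-1}z_iv_i$. The gadget together with the trail is partitioned by the triangles $v_iv_{i+1}z_i$ and $z_{i-1}z_iu_i$ and the $\ell/3$ original triangles.

This batch also contains a \emph{parity switch} rooted at $v$ and $v+1$, for each $v<n$. An octahedron with parts $V_1,V_2,V_3$ and all arcs from $V_i$ to $V_{i+1}$ (indices modulo $3$) has two partitions into directed triangles. Passing from one to the other exchanges the ends of two corners at each of its six vertices. Take $K_7$ and cut one edge into two half-edges. Regard the half-edges as $v$ and $v+1$, and the other twenty edges as new vertices. For each node of $K_7$ put an octahedron on the six objects incident with it. In a patch that uses all arcs, flipping all seven octahedra changes the parity of the number of link cycles at $v$ and $v+1$, and nowhere else.

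Let $A$ consist of the arcs from Batches 2 and 3, and let $\cA$ consist of all triangles named in Batch 3. Every arc of $X\cup A$ lies in $O(1)$ members of $\cA$. For every balanced $L\subseteq X$ with $3\mid|L|$, members of $\cA$ partition $L\cup A$, and each parity switch can be flipped independently.

\smallskip\noindent\emph{Batch 4.} A \emph{torus} has vertex set $\mathbb Z_m$ and arcs $i\to i+1$, $i\to i+2$ and $i+3\to i$. It is partitioned both by the \emph{white} triangles $(i,i+2,i+3)$ and by the \emph{black} triangles $(i,i+1,i+3)$. At a vertex $i$, put
$$(a_1,a_2,a_3)=(i+3,i-2,i-1),\qquad(b_1,b_2,b_3)=(i+2,i+1,i-3).$$
The white corners are $a_j\mapsto b_j$, and the black corners are $a_j\mapsto b_{j+1}$, with indices modulo $3$. We are free to shift these indices cyclically.

For each $T\in\cA$ add a torus whose white triangle $(0,2,3)$ is $T$. We call it the \emph{booster} of $T$. At its three roots we index the corners so that the corner of $T$ is $a_1\mapsto b_1$.

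For each vertex $v$, let $e_1,\dots,e_k$ be the arcs of $X\cup A$ leaving $v$, where $k=k(v)\ge3$. Add $k-2$ tori whose only root is $0=v$. We call them the \emph{gates} at $v$. Let $\beta_i$ be the transposition $(i\ \,i+1)$, and compose permutations from left to right. In gate $j$ rename the neighbours of $v$ as $a_{j,i},b_{j,i}$, for $i\in\{j,j+1,j+2\}$. We do this so that the white corners are $a_{j,i}\mapsto b_{j,i}$, while the black corners permute the index $i$ by the $3$-cycle $\beta_j\beta_{j+1}$.

\smallskip\noindent\emph{Batch 5.} For every arc $e=(u\to v)$ in $X\cup A$ or in a torus, add one \emph{collar}. This is the triangle $v\to u\to z_e\to v$, with $z_e$ new.

\smallskip\noindent\emph{Batch 6.} Let $e=(v\to x)$ and $e'=(y\to v)$ be arcs with collars. A \emph{wire at $v$ from $x$ to $y$} consists of the triangles
$$z_{i-1}\to v\to z_i\to z_{i-1}\qquad(1\le i\le m),$$
where $z_0=z_e$, $z_m=z_{e'}$, and the other $z_i$ are new. With the two collars it creates a path from $x$ to $y$ in the link at $v$, which we denote by $x\Rightarrow y$. We add the following wires.
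\begin{itemize}
\item At every vertex of every torus, except the root of a gate, a wire $b_2\Rightarrow a_3$.
\item At every $v$ and for every $i\le k(v)$, a wire from the head of $e_i$ to $a_{j,i}$, where $j$ is the first gate involving $i$. Also a wire $b_{j,i}\Rightarrow a_{j+1,i}$ whenever both are defined. We call this sequence of wires \emph{strand} $i$.
\end{itemize}
Each end of each arc serves at most one wire. So the wires are arc-disjoint, and each new edge of a collar lies in at most one wire.

\subsubsection{Closing the links}
Let $P_0$ consist of $P$, all collars and wires, and all white triangles other than the members of $\cA$. It uses no arc of $X\cup A$.

The patch $P_0$ is open. To see this, recall that different new edges are different edges of $\G_0\setminus X_1$, so we may examine each role of a vertex separately. A new vertex of a wire receives a link path with two corners. A collar vertex receives a link path with at most three corners. Any other link cycle would have to alternate between wires and white corners. But no wire follows the white corner $a_3\mapsto b_3$ at a wire $b_2\Rightarrow a_3$, and a strand passes through its gates in increasing order.

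The wire $b_2\Rightarrow a_3$ makes a torus \emph{neutral} at that vertex. In the two colours the link contains
$$\begin{array}{lll}
\text{white:}&a_1\mapsto b_1,&a_2\mapsto b_2\Rightarrow a_3\mapsto b_3,\\
\text{black:}&a_1\mapsto b_2\Rightarrow a_3\mapsto b_1,\quad&a_2\mapsto b_3.
\end{array}$$
These pairs of paths have the same ends and cover the same vertices. So a change of colour does not affect the number of cycles in this link.

\begin{lemma}\label{lemclose}
Let $P'$ be obtained by adding triangles to $P_0$, and suppose that its unused arcs form $L\cup A$ with $L\subseteq X$. Suppose also that every link cycle of $P'$ has a corner leaving along an arc of $X$. Then $P$ has a completion consisting of $P$, the triangles of $P'\setminus P_0$, the collars and wires, and one colour class of each torus with the members of $\cA$ omitted.
\end{lemma}

\begin{proof}
The graph $L$ is balanced, and $3\mid|L|$ by (A2). Partition $L\cup A$ by members of $\cA$ and add them to $P'$. Now all arcs are used. By \eqref{parity} and (A2), the number of vertices with an even number of link cycles is even. Flip parity switches along $1,2,\dots,n$ until every link has an odd number of cycles.

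Every link cycle has a corner leaving along an arc of $X\cup A$, and so it passes through a strand. Fix $v$. After strand $i$ ends, the link next enters some strand $\pi(i)$. This defines a permutation $\pi$ of $[k]$, whose cycles correspond to the link cycles at $v$. If the gates in a set $J$ are turned black, then the link cycles correspond instead to the cycles of $\omega\pi$, where $\omega=\prod_{j\in J}\beta_j\beta_{j+1}$ in increasing order.

Choose $i_1<\dots<i_s$ so that the pairs $\{i_l,i_l+1\}$ form a spanning tree on the cycles of $\pi$. Then $s$ is even. Also $\beta_{i_1}\cdots\beta_{i_s}\pi$ is a single cycle, since each multiplication merges two cycles. Take
$$J=[i_1,i_2)\cup[i_3,i_4)\cup\dots\cup[i_{s-1},i_s).$$
The product telescopes to $\omega=\beta_{i_1}\cdots\beta_{i_s}$, so the link at $v$ becomes a single cycle. These gates are neutral at all other vertices, and so we can do this at every $v$.

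Finally, for each member of $\cA$ that was used, its booster is now entirely white. Turn it black. This removes that member, and is neutral at every vertex.
\end{proof}

\subsection{The second moment for the absorber}

In this subsection $\a=1$. Given the past, any $s$ specified new vertices then take specified values with probability at most $(2/n)^s$.

Let $Z$ be a set of pairs, with degrees $d_Z$, and let $\theta\ge1$. The placement of a new vertex creates at most eight edges. It creates one in $Z$ with conditional probability at most $(2/n)\sum d_Z(u)$, summed over its earlier neighbours $u$. Each $u$ is an earlier neighbour at most $\Delta$ times, so these bounds always sum to at most $4\Delta|Z|/n$. Taking successive conditional expectations, and including $X_1$, we obtain
\begin{equation}\label{edgespread}
\E\,\theta^{|Z\cap B|}\le\exp\{(2\k\theta+4\theta^8\Delta/n)|Z|\}.
\end{equation}

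Let $Q$ be a set of triples that covers no pair more than twice, and put $\lambda=n/t$. For a collar or a wire $C$, put $\Phi_C=(1+\lambda)^{|Q\cap C|}$. For a torus $C$, let $\Phi_C$ be the larger of the corresponding quantities for its two colour classes, with the root triangle of a booster omitted. Let $\Phi=\prod_C\Phi_C$, with $\Phi=1$ if the construction stopped.

\begin{lemma}\label{lemabs}
If $t$ is a sufficiently large constant, then $\E\,\Phi\le\exp\{n^{-\e/4}|Q|\}$.
\end{lemma}

\begin{proof}
Let $\partial Q$ be the set of pairs covered by $Q$, and let $d(v)$ be the degree of $v$ in $Q$. We bound the contribution of each gadget conditional on everything placed before it. We use the expansion
$$(1+\lambda)^{|Q\cap C|}=\sum_{I\subseteq C}\lambda^{|I|}\mathbf 1(I\subseteq Q).$$

Suppose that $I$ can be ordered so that each triple contains a \emph{fresh} vertex, meaning a new vertex that lies in no earlier triple of $I$. If a triple has $s$ fresh vertices, there are at most $2n^{s-1}$ ways to place them so that it lies in $Q$. So each triple contributes a factor of at most $16/n$ to our bound on $\Pr(I\subseteq Q)$. There are three improvements:
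\begin{itemize}
\item a triple of three fresh vertices gains a further factor $3|Q|/n^2$;
\item a triple of two fresh vertices and a root $v$ gains a further factor $d(v)/n$;
\item a triple with two roots cannot lie in $Q$ unless that pair of roots is in $\partial Q$.
\end{itemize}
Below, $\gamma$ denotes a constant of size $O(1/t)$.

\smallskip\noindent\emph{Wires.} Index the triangles of a wire at $v$ by $[m]$. Let $h$ be the number of the pairs $vz_0,vz_m$ that lie in $\partial Q$. If $I\ne[m]$, order it from both ends towards a missing index. Then every triple has a fresh vertex.

The sets $I\ne[m]$ that consist of an initial and a final segment, possibly empty, contribute at most $\theta_1^h$ in total, where $\theta_1=(1-16/t)^{-1}$. Any other $I\ne[m]$ has a maximal run that avoids $1$ and $m$. The first triple of this run in our order has two fresh vertices. So these sets contribute at most $(1+16/t)^md(v)/n$. For $I=[m]$, ignore one triple. The contribution is at most $n(16/t)^{m-1}\le1/n$, and is zero if $d(v)=0$. Hence
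$$\E\,\Phi_C\le\theta_1^h\exp\{n^\gamma d(v)/n\}.$$
We charge the factor $\theta_1^h$ to the new collar edges that lie in $\partial Q$.

\smallskip\noindent\emph{Collars.} Consider a collar on $uv$ with new vertex $z$. Put $\theta_2=\theta_1^2(1+4/t)=1+O(1/t)$. Treating the cases $uv\in\partial Q$ and $uv\notin\partial Q$ separately, we get
$$\E\left(\Phi_C\,\theta_1^{|\{uz,vz\}\cap\partial Q|}\right)\le\theta_2^{\mathbf 1(uv\in\partial Q)}\exp\{8(d(u)+d(v))/n\}.$$
We charge the factor $\theta_2$ to $uv$.

\smallskip\noindent\emph{Tori.} Put $w=|Q|/n^2+\sum d(v)/n$, summed over the roots. Let $h=1$ if some pair of roots lies in $\partial Q$, and $h=0$ otherwise. Index the triangles of one colour by $i\in\mathbb Z_m$ as in Batch 4, and let $I$ be a non-empty set of them.

Suppose that $I$ misses $j,j+1,j+2$ for some $1\le j\le m-3$. Order it as a subsequence of
$$0,1,\dots,j-1,\ m-1,m-2,\dots,j+3.$$
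Triangle $0$, if present, is not a root triangle and so has a fresh vertex. A later triangle $i$ has the fresh vertex $i+3$ in the first part and $i$ in the second. One of the three improvements applies to the first triple, so
$$\lambda^{|I|}\,\Pr(I\subseteq Q)\le3(w+h)(16/t)^{|I|}.$$
If there is no such $j$, put $I'=I\setminus\{1,2,3\}$. Then $|I'|\ge m/4\ge3\log n$, so $\lambda^{|I|}\le(e\lambda)^{|I'|}$. The previous case applies to $I'$, and each $I'$ arises from at most eight sets $I$. Summing over both colours gives
$$\sum_{I\ne\emptyset}\lambda^{|I|}\,\Pr(I\subseteq Q)=O\big((w+h)(1+16e/t)^m\big).$$

Let $J\le3m$ be the number of new edges of the torus that lie in $\partial Q$. Then $\Pr(J>0)=O(mw)$, and $\theta_2^{3m}=n^{O(1/t)}$. Since
$$\Phi_C\,\theta_2^J\le1+\theta_2^{3m}\Big(\mathbf 1(J>0)+\sum_{I\ne\emptyset}\lambda^{|I|}\mathbf 1(I\subseteq Q)\Big),$$
we conclude that
$$\E\left(\Phi_C\,\theta_2^J\right)\le1+n^\gamma(w+h)\le(2n^\gamma)^h\exp\{n^\gamma w\}.$$

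\smallskip
Now take conditional expectations in the reverse of the order of placement. Every vertex is a root of at most $\Delta$ gadgets. So the product of all the exponential factors is always at most $\exp\{O(n^\gamma\Delta|Q|/n)\}$. The only other factors that remain are charged to edges of $X\cup A$ in $\partial Q$. Each such edge has one collar and lies in $O(1)$ boosters, so its charge is at most $\theta=n^{O(1/t)}$. Apply \eqref{edgespread} with this $\theta$ and $Z=\partial Q$, where $|Z|\le3|Q|$. This gives
$$\E\,\Phi\le\exp\{n^{O(1/t)-\e/3}|Q|\},$$
which is sufficient when $t$ is large.
\end{proof}

\subsection{Completing the patch (the proof of Theorem \ref{thaux})}

Build the absorber, and let $\cE$ be the event that the construction did not stop. For the second part of the theorem we include one more condition in $\cE$: for every edge $g$ of $\G$ with an arc unused by $P$, at most $100/\e$ edges of $B$ lie in a triple of $\cW$ with $g$. There are $O(\log n)$ candidate edges for each $g$. So \eqref{edgespread} with $\theta=n^{\e/30}$ shows that this condition fails for $g$ with probability $O(n^{-3})$. Hence $\Pr(\cE)\ge1/2$. Fix an absorber for which $\cE$ holds.

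Let $G_0$ consist of the arcs of $\G$ that are neither used by $P_0$ nor in $X\cup A$. It is balanced, and contains both arcs of every edge of $\G_0\setminus B$. A common neighbour in $\G_0\setminus B$ is automatically good. So $(P_0,G_0)$ is $(2\xi_1,\a)$-typical.

For the first part of the theorem, put $D_0=\log n$ and take $\cT_0$ from Lemma~\ref{lemregular}. For the second part, put $D_0=\La$. Let $\cT_0$ consist of the directed triangles of $G_0$ whose vertex sets are in $\cW$ and which have at least two edges in $\G_0\setminus B$. These are safe, and $\cT_0$ is $D_0$-regular by (A3) and $\cE$.

Put $\a_0=\a$, and define
$$\rho_i=D_i^{-\sigma},\qquad\a_{i+1}=\rho_i\a_i,\qquad D_{i+1}=\a_{i+1}^{-1/2}.$$
Thus $\a_{i+1}=\a_i^{1+\sigma/2}$ for $i\ge1$, and $\sum\rho_i=o(1)$. Let $M$ be the first index with $\a_M\le\k^5$. Then $M=O(\log\log n)$ and $\a_M\ge\k^{10}=n^{-1/20}$. At stage $i=0,\dots,M-1$, apply Lemma~\ref{lemstep} to $(P_i,G_i)$ and $\cT_i$ to obtain $(P_{i+1},G_{i+1})$. For $i\ge1$ the family $\cT_i$ is supplied by Lemma~\ref{lemregular}. Every pair $(P_i,G_i)$ is $(\xi_0,\a_i)$-typical.

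We now cover the arcs $u\to v$ of $G_M$ one at a time by triangles $u\to v\to w\to u$. We choose $w$ uniformly, subject to three conditions:
\begin{itemize}
\item the other two arcs are unused arcs of $X_1$;
\item $w$ has been chosen fewer than $\k^{5/2}n$ times;
\item the corner at $u$ closes no link cycle.
\end{itemize}
The degrees of $G_M$ are $O(\k^5n)$, so these conditions exclude only $O(\k^{5/2}n)$ of the paths of length two in $X_1$. At least $\a^2\k^2n/4$ choices remain. The corners at $v$ and $w$ leave along arcs of $X$. So the resulting patch satisfies the hypotheses of Lemma~\ref{lemclose}, and $P$ has a completion.

It remains to prove \eqref{overlap}, where $\a=1$. Let $F_1$ be the set of triples added at stages $i\ge1$ and in the final covering. Fix a set $T$ of triples. For each member specify a direction and a stage. For a member assigned to the final covering, specify also its arc in $G_M$. We may assume that the directed triangles are arc-disjoint.

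A triangle used at stage $i$ needs its three arcs to survive stages $0,\dots,i-1$, and must then lie in $\cT_i$. A triangle in the final covering needs one arc to survive all stages, and must then be chosen. We apply Lemmas~\ref{lemregular} and~\ref{lemstep} one stage at a time, and sum over the specifications. This gives $\Pr(T\subseteq F_1)\le(\eta_1/n)^{|T|}$, where
$$\eta_1=2\sum_{i=1}^{M-1}(2^i\a_i)^3\,\frac{8D_i}{\a_i^2}+6\cdot2^M\a_M\,\frac4{\k^2}=O(\a_1^{1/2})=O\big((\log n)^{-\sigma/2}\big).$$
Since $\lambda\le n$, it follows that $\E(1+\lambda)^{|Q\cap F_1|}\le e^{\eta_1|Q|}$ for every absorber in $\cE$.

The triples added at stage $0$ lie in $\cW$. So Lemma~\ref{lemclose} gives
$$(1+\lambda)^{|Q\cap F|}\le\Phi\cdot(1+\lambda)^{|Q\cap F_1|}.$$
Put $y=(\eta_1+n^{-\e/4})|Q|$. We use Lemma~\ref{lemabs}, together with $\Phi\ge1$ and $\Pr(\cE)\ge1/2$, to obtain
$$\E\left((1+\lambda)^{|Q\cap F|}\ \middle|\ \cE\right)\le1+2(e^y-1)\le e^{2y}.$$
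Hence the completion conditioned on $\cE$ satisfies \eqref{overlap} with $c_1=\sigma/3$. \qed

\section{Concluding remarks}
We have shown that a pair lying in fewer than two triples is the last obstruction to a triangular embedding of $K_n$ in the random hypergraph process. The argument gives no efficient way to find the embedding, because Lemma~\ref{lemmoment} is not constructive.

The constant $\xi$ in Theorem~\ref{thgenus} is small. We do not know the best minimum degree condition for a triangular embedding. It would also be interesting to know how small $p$ can be while $G_{n,p}$ still attains the Euler bound exactly.

\end{document}
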